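\documentclass[12pt]{amsproc}

\usepackage{amsmath,amssymb,setspace}
\usepackage[colorlinks, linkcolor=red, citecolor=blue, urlcolor=blue]{hyperref}

\newcommand{\rk}{{\rm rk}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\tors}{{\rm tors}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\title[Local formulas and small values for the entropy]{Local formulas and small values for the entropy of algebraic actions of amenable groups}
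\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Chung and Thom split the entropy of an algebraic action of an amenable group into one summand for each prime and one for $\infty$. We compute all of these summands, for every amenable group and every finitely presented module, in terms of lattices attached to F\o lner sets. The $p$-adic determinant formula conjectured by Chung and Thom turns out to be false, already for $\Z$, and becomes true if the limit is replaced by the lower limit. We also answer their Lehmer-type question in the negative: for suitable torsionfree amenable groups, among them the Basilica group and a finitely presented group, the summand at $\infty$ takes every value in $[0,\infty]$.
\end{abstract}

\maketitle

\onehalfspacing

\tableofcontents

\section{Introduction}

Let $\Gamma$ be a countable amenable group and $\cM$ a countable left $\Z\Gamma$-module. We write $\rho(\cM)\in[0,\infty]$ for the entropy of the induced action of $\Gamma$ on the compact dual group $\widehat\cM$. For $\Gamma=\Z^d$ it was determined by Lind-Schmidt-Ward \cite{LSW}. For general $\Gamma$, work of Deninger \cite{Den}, Deninger-Schmidt \cite{DS} and Li \cite{Li} led to the theorem of Li-Thom \cite[Theorem 1.2]{LT} that
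\begin{equation}\label{lithom}
\rho(\Z\Gamma^{\oplus n}/\Z\Gamma^{\oplus n}f)=\log\det\!{}_\Gamma(f)
\end{equation}
for every non-zero-divisor $f\in M_n(\Z\Gamma)$, where $\det_\Gamma$ is the Fuglede-Kadison determinant. Their results extend to modules that have a finite resolution by finitely generated free modules.

Following the work of Lind-Ward \cite{LiWa} on solenoids, Chung and Thom \cite[Theorem 5.2]{CT} proved that
\begin{equation}\label{decomp}
\rho(\cM)=\rho_\infty(\cM)+\sum_p\rho_p(\cM)
\end{equation}
whenever $\rho(\cM)<\infty$. They evaluated the summands for $\cM=\Z\Gamma/\Z\Gamma f$ when $\Gamma$ is torsionfree and elementary amenable, conjectured a local formula for $\rho_p$ over other groups, and asked whether the positive values of $\rho$ stay away from zero if $\Gamma$ is torsionfree. In this note we compute the summands in \eqref{decomp}, and we settle the conjecture and the question.

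Let $\cM=\Z\Gamma^{\oplus n}/\Z\Gamma^{\oplus m}f$ for an arbitrary $m\times n$ matrix $f$ over $\Z\Gamma$. For a finite set $F\subset\Gamma$, the $F$-translates of the rows of $f$ span a lattice $\Lambda_F$. Its covolume is the height of the rational subspace $\Q\Lambda_F$ times the order of the finite group $\tors(\Z\Gamma^{\oplus n}/\Lambda_F)$. Our main result, Theorem \ref{main}, says that this factorization converges to \eqref{decomp} term by term as $F$ becomes more and more invariant. That is,
$$\rho_p(\cM)=\lim_F\frac{\log|(\Z\Gamma^{\oplus n}/\Lambda_F)_p|}{|F|}$$
for every prime $p$, where the subscript denotes the $p$-primary part, and
$$\rho_\infty(\cM)=\lim_F\frac{\log {\rm height}(\Q\Lambda_F)}{|F|},\qquad \rho(\cM)=\lim_F\frac{\log\vol(\Lambda_F)}{|F|}$$
if the von Neumann rank of $\cM$ is zero. In the remaining case $\rho(\cM)=\rho_\infty(\cM)=\infty$. No assumption is made on zero-divisors or resolutions, and the formula for $\rho_p$ does not need $\rho(\cM)<\infty$. For $\cM$ annihilated by $p$, approximation results of this kind go back to Elek \cite{El1,El2}. The difficulty over $\Z$ is that a few very large elementary divisors might contribute to the limit. We exclude this by means of a formula for the entropy in terms of Gaussian sums, Theorem \ref{gauss}, which is valid for all finitely generated modules.

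Such contributions do occur for the square matrices $f_F$ in the conjecture of Chung and Thom. For every prime $p$ and every $\Gamma$ with an element of infinite order we give a counterexample (Theorem \ref{counter}). For every $\Gamma$ we prove the conjectured formula with $\liminf$ in place of $\lim$ (Theorem \ref{liminf}).

The question on small values \cite[Question 4.7]{CT} is Lehmer's problem if $\Gamma=\Z$. L\"uck \cite{Lu2} posed it for determinants over arbitrary groups. He noted that there is no gap if $\Gamma$ has finite subgroups of unbounded order, and that the group of the Weeks manifold has a determinant between $1$ and Lehmer's number $1.17628\ldots$. Ben Aribi \cite{BA} obtained the bound $2/\sqrt3$ for torsionfree groups with a non-abelian free subgroup, and smaller bounds for some of them. These torsionfree examples are not amenable, and we know of no earlier torsionfree group for which the gap was shown to be absent. In Section \ref{values} we find that over the torsionfree, virtually abelian group $\Z^k\rtimes\Z$ an element with three terms satisfies
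$$\log\det(1-t+x_0t)\sim\sqrt{\frac{\pi}{24k}}\qquad(k\to\infty).$$
It follows that the answer to the question is negative for a metabelian group, for a finitely generated solvable group, for the Basilica group and for a finitely presented amenable group, all of them torsionfree. For the first two we determine exactly which sequences $(\rho_\infty,\rho_2,\rho_3,\rho_5,\dots)$ occur. Lehmer's original problem is not touched, and the case of a fixed polycyclic group remains open.

\section{The entropy and its primary components}

All modules are countable left $\Z\Gamma$-modules, and $\N$ contains $0$. A non-empty finite set $F\subset\Gamma$ is $(K,\delta)$-\emph{invariant} if $|FK\setminus F|\le\delta|F|$. The symbols $\lim_F$ and $o(1)$ refer to the limit in which the finite set $K$ grows and $\delta$ tends to zero. Sources that work with left invariance are translated by $F\mapsto F^{-1}$. We use four known results.

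\begin{enumerate}
\item[(A)] \emph{Addition formula} \cite{Li}. If $\cM'\subset\cM$, then $\rho(\cM)=\rho(\cM')+\rho(\cM/\cM')$.
\item[(P)] \emph{Peters' formula} \cite{Pe}; for amenable groups see \cite[Theorem 3.1]{CT} and \cite{DGV}. With $\cE$ running through the non-empty finite subsets of $\cM$,
$$\rho(\cM)=\sup_{\cE}\lim_F\frac{\log|\sum_{s\in F}s\cE|}{|F|}.$$
Hence $\rho$ is continuous along increasing unions and additive on countable direct sums.
\item[(O)] \emph{Ornstein-Weiss lemma} \cite[Theorem 6.1]{LW}. If a non-negative function $\psi$ on finite subsets of $\Gamma$ is monotone, subadditive and invariant under left translation, then $\lim_F\psi(F)/|F|$ exists.
\item[(T)] \emph{Tiling theorem} \cite[Theorem 4.3]{DHZ}. Given $K$ and $\delta$, there are finitely many $(K,\delta)$-invariant sets $T_1,\dots,T_l$ such that $\Gamma$ is a disjoint union of tiles of the form $cT_j$.
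\end{enumerate}

In (T) we may assume that $e\in T_j$ for all $j$, so that different tiles have different centers $c$. If $K'$ is a finite set containing all $T_j$, then
\begin{equation}\label{cover}
\text{the tiles $cT_j$ with $cK'\subset F$ cover $(1-o(1))|F|$ points of $F$,}
\end{equation}
because they cover every $g$ with $gK'^{-1}K'\subset F$.

For a set $\Sigma$ of primes and an abelian group $\cM$, let $\cM_\Sigma$ consist of the elements killed by some product of primes from $\Sigma$. We write $\cM_p$ if $\Sigma=\{p\}$ and $\tors(\cM)$ if $\Sigma$ contains all primes. For a module $\cM$ we put
$$\rho_p(\cM):=\rho(\cM_p),\qquad\rho_\infty(\cM):=\rho(\Q\otimes_\Z\cM).$$
The next lemma is a small variation on \cite[Section 5]{CT}.

\begin{lem}\label{primary}
For every module $\cM$ we have $\rho_\infty(\cM)=\rho(\cM/\tors(\cM))$, and \eqref{decomp} holds. If $\rho(\cM)<\infty$, then $\rho_p(\cM)$ is the invariant defined in \cite{CT}.
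\end{lem}
\begin{proof}
The module $\Q\otimes_\Z\cM$ is an increasing union of copies of $\cM/\tors(\cM)$, which gives the first claim. Since $\tors(\cM)=\bigoplus_p\cM_p$, Equation \eqref{decomp} follows from (A) and (P). Likewise $\Z[1/p]\otimes_\Z\cM$ is an increasing union of copies of $\cM/\cM_p$. The invariant of \cite{CT} equals $\rho(\cM)-\rho(\Z[1/p]\otimes_\Z\cM)$, and by (A) this is $\rho(\cM_p)$.
\end{proof}

\section{Gaussian sums and their properties}

For $\sigma\geq1$ and a subset $Y$ of a translate of $\Z^d$ in $\R^d$, set
$$\theta_\sigma(Y):=\sum_{y\in Y}e^{-\pi\|y\|^2/\sigma^2}.$$
For a subgroup $L\subset\Z^d$, let $\vol(L)\geq1$ be the covolume of $L$ in $\R L$, with $\vol(0)=1$. Using $\theta_\sigma$ in place of a count of short vectors is a familiar device in the geometry of numbers, see Banaszczyk \cite{Ba} and Bost \cite{Bo}. The following estimates are standard there.

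\begin{lem}\label{lattice}
Let $L\subset\Z^d$ be a subgroup of rank $r$.
\begin{enumerate}
\item[(i)] For all $x\in\R^d$, we have $e^{-\pi\|x\|^2/\sigma^2}\theta_\sigma(L)\le\theta_\sigma(x+L)\le\theta_\sigma(L)$.
\item[(ii)] If $L$ contains $r$ linearly independent vectors of norm at most $C$, then
$$0\le\log\vol(L)+\log\theta_\sigma(L)-r\log\sigma\le\frac{\pi C^2r}{4\sigma^2}.$$
\end{enumerate}
\end{lem}
\begin{proof}
(i) Pairing $y$ with $-y$ gives
$$\theta_\sigma(x+L)=e^{-\pi\|x\|^2/\sigma^2}\sum_{y\in L}e^{-\pi\|y\|^2/\sigma^2}\cosh\left(2\pi\langle x,y\rangle/\sigma^2\right),$$
and the lower bound follows. For the upper bound we may replace $x$ by its orthogonal projection to $\R L$. By Poisson summation, the function $x\mapsto\theta_\sigma(x+L)$ on $\R L/L$ has positive Fourier coefficients, so its maximum is at $0$.

(ii) Expand $x\in\R L$ in the given vectors, and round the coefficients to neighbouring integers at random, independently and without bias. The expected squared error is at most $C^2r/4$. So every class in $\R L/L$ has a representative with $\|x\|^2\le C^2r/4$, and by (i)
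$$e^{-\pi C^2r/4\sigma^2}\theta_\sigma(L)\le\theta_\sigma(x+L)\le\theta_\sigma(L)\qquad(x\in\R L).$$
The mean of the middle term over $\R L/L$ is $\sigma^r/\vol(L)$.
\end{proof}

Fix $n$ and let $\cP:=\Z\Gamma^{\oplus n}$, with the Euclidean norm for which the standard $\Z$-basis is orthonormal. For a submodule $\cN\subset\cP$ and a finite set $E\subset\Gamma$, let $\cN[E]$ be the group of elements of $\cN$ supported in $E$. Note that $s\in\Gamma$ maps $\cN[E]$ isometrically onto $\cN[sE]$.

\begin{lem}\label{exists}
For every submodule $\cN\subset\cP$ and $\sigma\ge1$, the limit
$$\tau_\sigma(\cN):=\lim_F\frac{\log\theta_\sigma(\cN[F])}{|F|}$$
exists and is finite. Moreover, $\tau_\sigma(\cP)=n\log\sigma+O(\sigma^{-2})$.
\end{lem}
\begin{proof}
Put $\varphi(E)=\log\theta_\sigma(\cN[E])$ and $\kappa=n\log\theta_\sigma(\Z)$. For disjoint $E,E'$ we claim that
$$\varphi(E)+\varphi(E')\le\varphi(E\cup E')\le\varphi(E)+\kappa|E'|.$$
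The first inequality holds since $\cN[E\cup E']$ contains the orthogonal sum of $\cN[E]$ and $\cN[E']$. For the second, sort the elements of $\cN[E\cup E']$ by their restriction $z$ to $E'$. Those with a given $z$, if there are any, form a set $z+x+\cN[E]$ with $x\in\cP[E]$. By Lemma \ref{lattice}(i) they contribute at most $e^{-\pi\|z\|^2/\sigma^2}\theta_\sigma(\cN[E])$, and we sum over $z\in\cP[E']$.

Thus $\psi(E)=\kappa|E|-\varphi(E)$ takes values in $[0,\kappa|E|]$, is monotone, and is subadditive on disjoint sets and hence on all sets. Now apply (O). Finally $\tau_\sigma(\cP)=\kappa$, and we use Lemma \ref{lattice}(ii) for $L=\Z$.
\end{proof}

It is important for us that $\tau_\sigma(\cN)$ can also be read off from smaller lattices.

\begin{definition}
A family of subgroups $L_F\subset\cN$, indexed by the finite subsets of $\Gamma$, \emph{exhausts} $\cN$ if
\begin{enumerate}
\item there is a finite set $S\ni e$ with $L_F\subset\cN[FS]$ for all $F$, and
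\item for each $x\in\cN$ there is a finite set $K$ such that $sK\subset F$ implies $sx\in L_F$.
\end{enumerate}
\end{definition}

\begin{lem}\label{exhaust}
If $(L_F)$ exhausts $\cN$, then $\lim_F|F|^{-1}\log\theta_\sigma(L_F)=\tau_\sigma(\cN)$.
\end{lem}
\begin{proof}
The sets $FS$ become more and more invariant with $F$, and $|FS|/|F|\to1$. So the upper limit is at most $\tau_\sigma(\cN)$. Given $\varepsilon>0$, Lemma \ref{exists} and (T) provide a tiling whose shapes satisfy $\log\theta_\sigma(\cN[T_j])\geq(\tau_\sigma(\cN)-\varepsilon)|T_j|$. The groups $\cN[T_j]$ are finitely generated. Hence there is a finite set $K'\supset\bigcup_jT_j$ such that $cK'\subset F$ implies $c\,\cN[T_j]\subset L_F$ for all $j$. Then $L_F$ contains the orthogonal sum of the groups $c\,\cN[T_j]$ over the tiles in \eqref{cover}. Since $\theta_\sigma$ is multiplicative on orthogonal sums, the lower limit is at least $\tau_\sigma(\cN)-\varepsilon$.
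\end{proof}

\begin{thm}\label{gauss}
For any submodules $\cN\subset\cN'\subset\cP$, we have
$$\rho(\cN'/\cN)=\lim_{\sigma\to\infty}\big(\tau_\sigma(\cN')-\tau_\sigma(\cN)\big)\in[0,\infty].$$
\end{thm}
\begin{proof}
For a non-empty finite set $\cE\subset\cN'$, let $\nu_F(\cE)$ be the number of classes modulo $\cN$ that meet $\sum_{s\in F}s\cE$. By (P), $\rho(\cN'/\cN)=\sup_\cE\lim_F|F|^{-1}\log\nu_F(\cE)$.

Suppose that the elements of $\cE$ are supported in $K\ni e$, and put $b=|K|\max_{x\in\cE}\|x\|$. Every $y\in\sum_{s\in F}s\cE$ lies in $\cN'[FK]$ and has coordinates of absolute value at most $b$. Thus $\|y\|^2\le nb^2|FK|$. Applying Lemma \ref{lattice}(i) to $\nu_F(\cE)$ different cosets $y+\cN[FK]$, we obtain
$$\theta_\sigma(\cN'[FK])\geq\nu_F(\cE)\,e^{-\pi nb^2|FK|/\sigma^2}\,\theta_\sigma(\cN[FK]).$$
Therefore $\lim_F|F|^{-1}\log\nu_F(\cE)\le\tau_\sigma(\cN')-\tau_\sigma(\cN)+\pi nb^2/\sigma^2$. As $b$ does not depend on $\sigma$, this shows
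$$\rho(\cN'/\cN)\le\liminf_{\sigma\to\infty}\big(\tau_\sigma(\cN')-\tau_\sigma(\cN)\big).$$

Conversely, fix $\sigma$ and $\varepsilon>0$. Choose a tiling with $\log\theta_\sigma(\cN'[T_j])>(\tau_\sigma(\cN')-\varepsilon)|T_j|$ for all $j$. Then choose finite sets $\cE_j\subset\cN'[T_j]$ for which $\log\theta_\sigma(\cE_j)$ still obeys this bound, and put $\cE=\{0\}\cup\bigcup_j\cE_j$. Let $Y_F$ be the sum of the sets $c\,\cE_j$ over the tiles $cT_j\subset F$. The summands are mutually orthogonal, so by \eqref{cover}
$$\log\theta_\sigma(Y_F)\geq(\tau_\sigma(\cN')-\varepsilon-o(1))|F|.$$
On the other hand, $Y_F$ lies in $\cP[F]$ and in $\sum_{s\in F}s\cE$, so it meets at most $\nu_F(\cE)$ cosets of $\cN[F]$. Lemma \ref{lattice}(i) gives $\theta_\sigma(Y_F)\le\nu_F(\cE)\,\theta_\sigma(\cN[F])$. We conclude that $\tau_\sigma(\cN')-\tau_\sigma(\cN)\le\rho(\cN'/\cN)+\varepsilon$ for every $\sigma$.
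\end{proof}

For $\cM=\cP/\cN$, let $\cN^\Sigma\subset\cP$ be the preimage of $\cM_\Sigma$. Theorem \ref{gauss}, applied to $\cN\subset\cN^\Sigma$ and to $\cN^\Sigma\subset\cP$, expresses every term of \eqref{decomp} through Gaussian sums for every finitely generated module. If $\cN$ is finitely generated as well, the parameter $\sigma$ can be eliminated, as we show next.

\section{The primary components of a finitely presented module}

Let $f$ be an $m\times n$ matrix over $\Z\Gamma$ with rows $w_1,\dots,w_m\in\cP$. Put $\cN=\Z\Gamma^{\oplus m}f$ and $\cM=\cP/\cN$. Fix a finite set $S\ni e$ that contains the supports of the rows, and $C\geq1$ with $\|w_i\|\le C$ for all $i$. Let
$$\Lambda_F:=\sum_{s\in F}\sum_{i=1}^m\Z\,sw_i\subset\cN[FS],$$
and let $r_F$ be the rank of this group. We define
$$d_p(F):=\log|(\cP/\Lambda_F)_p|,\qquad d_\infty(F):=\log\vol(\cP\cap\Q\Lambda_F).$$
The number $d_\infty(F)$ is the logarithmic height of the subspace $\Q\Lambda_F$ in the sense of Schmidt \cite{Sch}. Since $\tors(\cP/\Lambda_F)=(\cP\cap\Q\Lambda_F)/\Lambda_F$, we have
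\begin{equation}\label{finite}
\log\vol(\Lambda_F)=d_\infty(F)+\sum_pd_p(F).
\end{equation}

The von Neumann rank of $\cM$ is $\rk(\cM)=\dim_{L(\Gamma)}(L(\Gamma)\otimes_{\Z\Gamma}\cM)$. The following fact is well known, see \cite{DM,El2}, and we include the short argument.

\begin{lem}\label{rank}
We have $\lim_Fr_F/|F|=n-\rk(\cM)$.
\end{lem}
\begin{proof}
Put $\alpha=n-\rk(\cM)$, and consider right multiplication by $f$ as a map $\ell^2(\Gamma)^m\to\ell^2(\Gamma)^n$. The closure of its image has von Neumann dimension $\alpha$ and its kernel has dimension $m-\alpha$, see \cite[Chapter 6]{Lu1}. Let $W$ be a closed invariant subspace and $V\subset W$ a subspace of vectors supported in a finite set $E$. The corresponding orthogonal projections satisfy $q_V\le q_Eq_Wq_E$, and taking traces gives $\dim V\le|E|\dim_{L(\Gamma)}W$. Hence $r_F\le\alpha|FS|$ and $m|F|-r_F\le(m-\alpha)|F|$.
\end{proof}

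\begin{thm}\label{main}
Let $\Gamma$ be a countable amenable group, $f$ any $m\times n$ matrix over $\Z\Gamma$, and $\cM=\Z\Gamma^{\oplus n}/\Z\Gamma^{\oplus m}f$.
\begin{enumerate}
\item[(i)] For every prime $p$ we have $\rho_p(\cM)=\lim_Fd_p(F)/|F|$. Moreover,
$$\sum_p\rho_p(\cM)=\lim_F\frac{\log|\tors(\cP/\Lambda_F)|}{|F|}\le n\log C.$$
\item[(ii)] The limits
$$c(f):=\lim_F\frac{\log\vol(\Lambda_F)}{|F|},\qquad c_\infty(f):=\lim_F\frac{d_\infty(F)}{|F|}$$
exist in $[0,n\log C]$ and satisfy $c(f)=c_\infty(f)+\sum_p\rho_p(\cM)$. As $\sigma\to\infty$,
\begin{equation}\label{twoterm}
\tau_\sigma(\cP)-\tau_\sigma(\cN)=\rk(\cM)\log\sigma+c(f)+O(\sigma^{-2}).
\end{equation}
\item[(iii)] If $\rk(\cM)=0$, then $\rho(\cM)=c(f)$ and $\rho_\infty(\cM)=c_\infty(f)$. If $\rk(\cM)>0$, then $\rho(\cM)=\rho_\infty(\cM)=\infty$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $\Sigma$ be any set of primes, possibly empty, and let $\Lambda_F^\Sigma\subset\cP$ be the preimage of $(\cP/\Lambda_F)_\Sigma$. We first check that the family $(\Lambda_F^\Sigma)$ exhausts $\cN^\Sigma$. Clearly $\Lambda_F^\Sigma\subset\cN^\Sigma[FS]$. If $x\in\cN^\Sigma$, then $qx=\sum_ig_iw_i$ with $g_i\in\Z\Gamma$ and $q$ a product of primes from $\Sigma$. Let $K$ be the union of the supports of the $g_i$. If $sK\subset F$, then $q\cdot sx\in\Lambda_F$, and so $sx\in\Lambda_F^\Sigma$.

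The group $\Lambda_F^\Sigma$ has rank $r_F$ and contains $r_F$ linearly independent vectors of the form $sw_i$. These have norm at most $C$, so Lemma \ref{lattice}(ii) applies. Put $\alpha=n-\rk(\cM)$. By Lemmas \ref{exhaust} and \ref{rank}, the lower and the upper limit of $|F|^{-1}\log\vol(\Lambda^\Sigma_F)$ both lie in the interval
$$\alpha\log\sigma-\tau_\sigma(\cN^\Sigma)+\left[0,\frac{\pi C^2n}{4\sigma^2}\right].$$
This holds for every $\sigma\ge1$. Hence the limit $c_\Sigma:=\lim_F|F|^{-1}\log\vol(\Lambda_F^\Sigma)$ exists, and
\begin{equation}\label{key}
\tau_\sigma(\cN^\Sigma)=\alpha\log\sigma-c_\Sigma+O(\sigma^{-2}).
\end{equation}
Hadamard's inequality gives $1\le\vol(\Lambda_F^\Sigma)\le C^{r_F}$, so that $0\le c_\Sigma\le n\log C$. Note that $c_\Sigma=c(f)$ if $\Sigma$ is empty, and $c_\Sigma=c_\infty(f)$ if $\Sigma$ contains all primes.

Now Theorem \ref{gauss} for $\cN\subset\cN^\Sigma$, together with \eqref{key}, yields
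$$\sum_{p\in\Sigma}\rho_p(\cM)=\rho(\cM_\Sigma)=c_\varnothing-c_\Sigma=\lim_F\frac{\log[\Lambda^\Sigma_F:\Lambda_F]}{|F|}=\lim_F\frac1{|F|}\sum_{p\in\Sigma}d_p(F).$$
This proves (i) and the first part of (ii). By Lemma \ref{exists} and \eqref{key},
$$\tau_\sigma(\cP)-\tau_\sigma(\cN^\Sigma)=\rk(\cM)\log\sigma+c_\Sigma+O(\sigma^{-2}),$$
which contains \eqref{twoterm}. By Theorem \ref{gauss}, the left side tends to $\rho(\cM/\cM_\Sigma)$. Taking for $\Sigma$ the empty set and the set of all primes, we get (iii) from Lemma \ref{primary}.
\end{proof}

The finiteness criterion in (iii) is due to Chung-Li \cite{CL}. Equation \eqref{twoterm} gives a precise meaning to the view expressed in \cite[Section 2]{CT} that the rank is a primary invariant and the entropy a secondary one: they are the first two coefficients of one expansion.

\begin{remark}\label{variant}
Fix a finite set $K\ni e$. The theorem and its proof remain valid if $\Lambda_F$ is replaced by the span of any set of translates $sw_i$ that contains all those with $s\in F$ and only such with $s\in FK$. Indeed, the rank of this span lies between $r_F$ and $r_{FK}$, and exhaustion is checked as before.

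One cannot, however, replace $\Lambda_F$ by $\cN[F]$. For $\Gamma=\Z$, $f=t-2$ and $F=\{1,t,\dots,t^k\}\cup\{t^{k^2}\}$, the lattice $\cN[F]$ has covolume at least $2^{k^2}$.
\end{remark}

\section{Computations with determinants}

Let $f\in M_n(\Q\Gamma)$ be a non-zero-divisor, by which we mean that right multiplication by $f$ is injective on $\Q\Gamma^{\oplus n}$. Consider the exterior product
$$\omega_F(f):=\bigwedge_{s\in F,\ 1\le i\le n}sw_i,$$
defined up to sign. Its coordinates are the maximal minors of the matrix with rows $sw_i$. Let $\|\omega_F(f)\|_\infty$ be their Euclidean norm and $\|\omega_F(f)\|_p$ the maximum of their $p$-adic absolute values. We write $v_p$ for the $p$-adic valuation.

As in \cite{CT}, put $L_p(f)=\rho_p(\Z\Gamma^{\oplus n}/\Z\Gamma^{\oplus n}f)$ if $f$ is integral. In general, put $L_p(f)=L_p(qf)-nv_p(q)\log p$, where $q$ is a common denominator. We can now give \cite[Theorem 6.1]{CT} the shape of the Lind-Ward formula, in which all places are treated alike.

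\begin{cor}\label{adelic}
For every place $v$ of $\Q$, the limit
$$\ell_v(f):=\lim_F\frac{\log\|\omega_F(f)\|_v}{|F|}$$
exists. We have $\ell_\infty(f)=\log\det_\Gamma(f)$, $\ell_p(f)=-L_p(f)$ and
$$\rho(\Q\Gamma^{\oplus n}/\Q\Gamma^{\oplus n}f)=\sum_{v}\ell_v(f).$$
\end{cor}
\begin{proof}
Multiplying $f$ by an integer $q\neq0$ adds $n\log|q|_v$ to $\ell_v(f)$. By the product formula we may thus assume that $f$ is integral. Then $r_F=n|F|$, so $\rk(\cM)=0$. The Cauchy-Binet formula gives $\|\omega_F(f)\|_\infty=\vol(\Lambda_F)$, and the Smith normal form gives $\log\|\omega_F(f)\|_p=-d_p(F)$. Now apply Theorem \ref{main} and \eqref{lithom}.
\end{proof}

For $f=\sum_sf_ss\in\Z\Gamma$, let $f_F$ be the square matrix $(f_{s^{-1}s'})_{s,s'\in F}$. If $f$ is a non-zero-divisor that is positive as an operator on $\ell^2(\Gamma)$, then $f_F$ is symmetric and positive definite, and $|F|^{-1}\log\det f_F$ tends to $\log\det_\Gamma(f)$ by \cite[Theorem 1.4]{LT}. At the end of \cite[Section 6]{CT} it is conjectured that, similarly,
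\begin{equation}\label{conj}
L_p(f)=\lim_F\frac{v_p(\det f_F)\log p}{|F|}.
\end{equation}
We have written the right side in the normalization that is forced by the case $f=p$. The following theorem gives the part of the conjecture that is true.

\begin{thm}\label{liminf}
Let $f\in\Z\Gamma$ be a positive non-zero-divisor and $p$ a prime. Then
$$L_p(f)=\liminf_F\frac{v_p(\det f_F)\log p}{|F|}.$$
More precisely, there are subsets $F'\subset F$ with $|F'|/|F|\to1$ along which \eqref{conj} holds.
\end{thm}
\begin{proof}
Put $d=|F|$ and $b=|FS|-d=o(d)$. Let $B$ be the $d\times(d+b)$ matrix with rows $sf$ for $s\in F$. The least valuation of a maximal minor of $B$ is $\mu:=d_p(F)/\log p$. One of these minors is $\det f_F$, so $v_p(\det f_F)\geq\mu$. By Theorem \ref{main}, the lower limit is at least $L_p(f)$.

It remains to find $F'\subset F$ with $|F'|=(1-o(1))d$ and $v_p(\det f_{F'})\le(1+o(1))\mu$. Such sets become more and more invariant with $F$, so the lower bound applies to them too. If $b=0$, take $F'=F$. Otherwise put $a=\lceil\sqrt{bd}\,\rceil$, so that $a/d\to0$ and $b/a\to0$. We may assume that $u:=d-b-a\geq1$.

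Let $e_1\le\dots\le e_d$ be the valuations of the elementary divisors of $f_F$. The least valuation of an $r\times r$ minor of $f_F$ is $e_1+\dots+e_r$. A maximal minor of $B$ of valuation $\mu$ uses at least $d-b$ columns from $F$, and Laplace expansion along $d-b$ of them shows that
$$e_1+\dots+e_{d-b}\le\mu.$$
In particular $e_u\le\mu/a$. Let $r\geq u$ be the largest index with $e_r=e_u$. Then
$$\mu':=e_1+\dots+e_r\le\mu+be_u\le(1+b/a)\mu.$$
Either $r=d$ or $e_r<e_{r+1}$. By the Smith normal form, the integral matrix $p^{-\mu'}\bigwedge^rf_F$ therefore has rank exactly one modulo $p$. It is also symmetric. A symmetric matrix $(z_{ij})$ of rank one over a field satisfies $z_{ij}^2=z_{ii}z_{jj}$, and so it has a non-zero diagonal entry. Hence some principal $r\times r$ minor of $f_F$ has valuation $\mu'$. Its index set is the desired $F'$.
\end{proof}

The limit in \eqref{conj} need not exist, even if $f$ is invertible in $\ell^1(\Gamma)$. We construct a kernel vector on a half-line with two holes that decays $p$-adically. For the unrelated failure of archimedean determinant approximation along finite quotients, see Kammeyer \cite{Ka}.

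\begin{thm}\label{counter}
Suppose that $\Gamma$ contains an element $t$ of infinite order, and let $p$ be a prime. There is a positive element $f\in\Z[t^{\pm1}]$, invertible in $\ell^1(\Gamma)$, such that $L_p(f)=0$ and
$$\limsup_F\frac{v_p(\det f_F)}{|F|}\geq\frac16.$$
In particular, \eqref{conj} fails for $\Gamma$ and $p$.
\end{thm}
\begin{proof}
Let $\beta,\bar\beta$ be the complex roots of $X^2+X+p^2$. They are not real and have absolute value $p$. Put
$$g(t)=2p+t+t^{-1},\qquad h(t)=\beta+pt+5pt^3+pt^5+\bar\beta t^6,\qquad f=g(t)h(t)h(t^{-1}).$$
The polynomial $t^6h(t^{-1})$ arises from $h$ by conjugating the coefficients. So $f$ has coefficients in $\Z[\beta]\cap\R=\Z$, and its exponents lie between $-7$ and $7$. For $|z|=1$ we have $g(z)\geq2$ and
$$z^{-3}h(z)=5p+2p\,{\rm Re}(z^2)+2\,{\rm Re}(\bar\beta z^3)\geq p.$$
Thus $f$ is strictly positive on the unit circle, and it is invertible in $\ell^1$ by Wiener's lemma.

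By Hensel's lemma we can embed $\Z[\beta]$ into $\Z_p$ so that $\beta\equiv-1$ and $\bar\beta\equiv0$ modulo $p$. Then $h\equiv-1$ and $f\equiv t+t^{-1}$ modulo $p$. As $t+t^{-1}$ is a non-zero-divisor in $\F_p\Gamma$, all $d_p(F)$ vanish, and $L_p(f)=0$.

Consider the power series
$$\psi=\sum_{j\geq0}\psi_jt^j:=\frac{\beta+pt}{h(t)}\in\Z_p[[t]].$$
Since $h\equiv\beta+pt$ modulo $t^3$, we have $\psi_0=1$ and $\psi_1=\psi_2=0$. So $\psi$ is supported in $J:=\{0\}\cup\{3,4,5,\dots\}$. The series whose $j$-th coefficient has valuation at least $j/6$ for all $j$ form a ring. It contains $\beta+pt$, $h$ and $1/h$, and so $v_p(\psi_j)\geq j/6$. Next,
$$\psi f=\big(\beta t^{-1}+(2p\beta+p)+(\beta+2p^2)t+pt^2\big)\big(\beta+pt^{-1}+5pt^{-3}+pt^{-5}+\bar\beta t^{-6}\big).$$
This Laurent polynomial has no terms of degree greater than $2$, and its constant term is
$$(2p\beta+p)\beta+(\beta+2p^2)p=2p(\beta^2+\beta+p^2)=0.$$
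Hence the coefficients of $\psi f$ vanish on $J$.

For $k\geq3$, let $J_k=\{t^j\mid j\in J,\ j\le k\}$, and let $y$ be the row vector $(\psi_j)_{j\in J,\,j\le k}$. By the above, each entry of $yf_{J_k}$ is an integral combination of the $\psi_j$ with $j>k$. So it has valuation at least $k/6$. Multiplying by the adjugate matrix and using $\psi_0=1$, we get
$$v_p(\det f_{J_k})\geq k/6\geq|J_k|/6.$$
This proves the theorem for $\Gamma=\Z$.

For general $\Gamma$, partition each left coset of $\langle t\rangle$ into blocks $c\{1,t,\dots,t^{k+7}\}$. Given $F$, let $F^{(k)}$ be the union of the sets $cJ_k$ over the blocks contained in $F$. The matrix $f_{F^{(k)}}$ is a direct sum of copies of $f_{J_k}$, so $v_p(\det f_{F^{(k)}})\geq|F^{(k)}|/6$. Moreover $\lim_F|F^{(k)}|/|F|=(k-1)/(k+8)$. Choosing first $k$ large and then $F$ sufficiently invariant, we can make $F^{(k)}$ as invariant as we like.
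\end{proof}

\section{Small values for the entropy}\label{values}

Chung and Thom ask whether, for each torsionfree amenable group $\Gamma$, there is $c>0$ such that no module has entropy in $(0,c]$. Our counterexamples are built from the groups
$$G_k:=\Z^k\rtimes\Z=\langle x_i\ (i\in\Z/k\Z),\ t\mid[x_i,x_j]=1,\ tx_it^{-1}=x_{i+1}\rangle$$
and the elements
$$u_k:=1-(1-x_0)t\in\Z G_k.$$
The group $G_k$ is torsionfree, and $A_k:=\langle x_0,\dots,x_{k-1},t^k\rangle\cong\Z^{k+1}$ has index $k$ in it. Determinants of elements of the form $1-at$ in crossed products were studied by Deninger \cite{Den2}, and the formula below is an elementary relative of his. The point is that a sum of $k$ independent terms of mean zero is divided by the index $k$.

\begin{thm}\label{small}
Let $\Gamma$ be an amenable group containing $G_k$. Then $u_k$ is a non-zero-divisor, the module $\cM=\Z\Gamma/\Z\Gamma u_k$ has no $\Z$-torsion, and
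$$\rho(\cM)=\rho_\infty(\cM)=\log\det\!{}_\Gamma(u_k)=\varepsilon_k:=\frac1k\int_{(S^1)^k}\max\Big\{0,\sum_{i=0}^{k-1}\log|1-z_i|\Big\}\,dz,$$
where $dz$ is the Haar probability measure. We have
$$0<\varepsilon_k\le\frac{\pi}{4\sqrt{3k}}\qquad\text{and}\qquad\lim_{k\to\infty}\sqrt k\,\varepsilon_k=\sqrt{\pi/24}.$$
\end{thm}
\begin{proof}
Let $R$ be $\Z$ or $\F_p$, and grade $RG_k$ by the exponent of $t$. For $y\neq0$, the elements $y$ and $yu_k$ have the same component of lowest degree. So right multiplication by $u_k$ is injective on $RG_k$, and hence on the free right $RG_k$-module $R\Gamma$. If $px=yu_k$ in $\Z\Gamma$, it follows that $p$ divides $y$, and so $x\in\Z\Gamma u_k$. Thus $\tors(\cM)=0$, and the first two equalities follow from Lemma \ref{primary} and \eqref{lithom}.

The Fuglede-Kadison determinant is unchanged by induction, and restriction to a subgroup of index $k$ raises it to the power $k$ \cite[Theorem 3.14]{Lu1}. The elements $1,t,\dots,t^{k-1}$ form a basis of $\Z G_k$ as a left $\Z A_k$-module, and
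$$t^iu_k=t^i-(1-x_i)t^{i+1}.$$
So right multiplication by $u_k$ is given by a $k\times k$ matrix over the commutative ring $\Z A_k$ with determinant $1-t^k\prod_i(1-x_i)$. Over a free abelian group, the Fuglede-Kadison determinant of such a matrix is the Mahler measure of its ordinary determinant. Therefore
$$k\log\det\!{}_\Gamma(u_k)=\int_{(S^1)^k}\int_{S^1}\log\Big|1-\zeta\prod_i(1-z_i)\Big|\,d\zeta\,dz,$$
and this equals $k\varepsilon_k$ by Jensen's formula in the variable $\zeta$.

The Fourier expansion $\log|1-e^{i\vartheta}|=-\sum_{j\geq1}\cos(j\vartheta)/j$ shows that the independent random variables $\log|1-z_i|$ have mean $0$ and variance $\pi^2/12$. Let $Z_k$ be their sum. Since $Z_k$ has mean zero and is not constant,
$$0<\varepsilon_k=\frac{\mathbb E|Z_k|}{2k}\le\frac1{2k}\sqrt{\frac{k\pi^2}{12}}=\frac{\pi}{4\sqrt{3k}}.$$
The variables $Z_k/\sqrt k$ are bounded in $L^2$, hence uniformly integrable. By the central limit theorem, $\mathbb E|Z_k|/\sqrt k$ tends to $\sqrt{2/\pi}\cdot\pi/\sqrt{12}$, which gives the last claim.
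\end{proof}

For $k\geq8$, the bound shows that $e^{\varepsilon_k}$ is smaller than Lehmer's number. To answer the question we need a single group that contains many $G_k$.

\begin{proposition}\label{groups}
Each of the following groups is torsionfree and amenable, and contains $G_k$ for infinitely many $k$.
\begin{enumerate}
\item The metabelian group $\big(\bigoplus_{k\geq1}\Z^k\big)\rtimes\Z$, where the generator of $\Z$ permutes the basis of each summand cyclically.
\item The finitely generated solvable group $\Z[H/H_0]\rtimes H$, where $H=\Z[1/2]\rtimes\Z$ is the Baumslag-Solitar group $BS(1,2)$ and $H_0=\Z\subset\Z[1/2]$.
\item The Basilica group.
\item A finitely presented ascending HNN extension of the Basilica group.
\end{enumerate}
\end{proposition}
\begin{proof}
The first case is clear. In the second case, the group is generated by $H$ and the basis vector $x_0$ given by the coset $H_0$. The orbit of $x_0$ under $t=2^{-j}\in\Z[1/2]$ consists of $2^j$ basis vectors, so $\langle x_0,t\rangle\cong G_{2^j}$.

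The Basilica group $B$ acts on the tree of binary words and is generated by the maps $a,b$ with
$$a(0w)=0w,\quad a(1w)=1b(w),\quad b(0w)=1w,\quad b(1w)=0a(w).$$
Grigorchuk and \.Zuk \cite{GZ} proved that $B$ is torsionfree and weakly branch. The latter implies that for each word $v$ some non-trivial element of $B$ fixes all words not beginning with $v$. Bartholdi and Vir\'ag \cite{BV} proved that $B$ is amenable and has a finitely presented ascending HNN extension. Such an extension is again torsionfree and amenable, so it remains to find the subgroups $G_k$ in $B$.

Odd powers of $b$ change the first letter, while $b^2(00w)=00w$ and $b^2(01w)=01b(w)$. By induction on $j$, the $b$-orbit of the word $v=(01)^j00$ has length $k=2^{j+1}$, and $b^k$ fixes every word beginning with $v$. Choose $x_0\neq1$ in $B$ that fixes all words not beginning with $v$, and put $x_i=b^ix_0b^{-i}$. The elements $x_0,\dots,x_{k-1}$ have infinite order and disjoint supports, so they generate a copy of $\Z^k$. Also $b^k$ and $x_0$ have disjoint supports, so $x_k=x_0$. This gives a homomorphism $G_k\to B$ with $t\mapsto b$.

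To see that it is injective, suppose that $b^l=\prod_ix_i^{n_i}$. The right side fixes $v$, so $k$ divides $l$. Then $b^l$ acts trivially on the support of each $x_i$. Hence all $n_i$ vanish, and so does $l$.
\end{proof}

\begin{thm}\label{range}
Let $\Gamma$ be a countable amenable group that contains $G_k$ for infinitely many $k$.
\begin{enumerate}
\item[(i)] The numbers $\rho(\Z\Gamma/\Z\Gamma f)=\log\det_\Gamma(f)$, for non-zero-divisors $f\in\Z\Gamma$, are dense in $[0,\infty)$.
\item[(ii)] Every number in $[0,\infty]$ is the entropy of a $\Q\Gamma$-module.
\item[(iii)] If $\Gamma$ is also torsionfree and elementary amenable, then the set of sequences $(\rho_\infty(\cM),(\rho_p(\cM))_p)$, with $\cM$ ranging over all modules, is exactly
$$[0,\infty]\times\prod_p\big(\N\cdot\log p\cup\{\infty\}\big).$$
\end{enumerate}
In particular, \cite[Question 4.7]{CT} has a negative answer for each group in Proposition \ref{groups}.
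\end{thm}
\begin{proof}
(i) We have $\log\det_\Gamma(u_k^j)=j\varepsilon_k$, and $\varepsilon_k>0$ tends to zero.

(ii) For the same reason, each element of $[0,\infty]$ is the sum of a finite or infinite series $\sum_j\varepsilon_{k_j}$ with $G_{k_j}\subset\Gamma$. By Theorem \ref{small} and (P), it is the entropy of $\bigoplus_j\Q\Gamma/\Q\Gamma u_{k_j}$.

(iii) The ring $\F_p\Gamma$ has no zero-divisors by Kropholler-Linnell-Moody \cite{KLM}, and \cite[Corollary 4.6]{CT} deduces that every module killed by $p$ has entropy in $\N\cdot\log p\cup\{\infty\}$. The module $\cM_p$ is an increasing union of finite iterated extensions of such modules. By (A) and (P), $\rho_p(\cM)$ lies in the same set. Conversely, let $\mathcal V$ be a $\Q\Gamma$-module and $n_p\in\N\cup\{\infty\}$. Then $\mathcal V\oplus\bigoplus_p(\F_p\Gamma)^{\oplus n_p}$ has $\rho_\infty=\rho(\mathcal V)$ and $\rho_p=n_p\log p$. Together with (ii), this proves the claim.
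\end{proof}

\begin{remark}
In the notation of \cite{Lu2}, all four Lehmer constants $\Lambda,\Lambda_1,\Lambda^w,\Lambda_1^w$ of these groups are equal to $1$. L\"uck also asks in \cite[Section 3]{Lu2} whether a bound on the number of non-zero coefficients forces a gap, as it does over $\Z$ by a theorem of Dobrowolski. The elements $u_k$ show that this fails for torsionfree groups with three coefficients. Three is optimal: over a torsionfree group, an element with at most two non-zero coefficients has integral determinant.
\end{remark}

Suppose that Lehmer's problem has a positive answer. Then the groups $\Z^d$ have a common gap $\lambda>0$, see \cite[Section 4]{CT}, and restriction to $A_k$ shows that $G_k$ has the gap $\lambda/k$. So one cannot expect a single $G_k$ to be a counterexample. We have not been able to decide the following.

\begin{question}
Is there a polycyclic group whose modules have arbitrarily small positive entropy? Does this happen for the integral Heisenberg group?
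\end{question}

\section{Torsion in the homology of F\o lner subcomplexes}

We close with a topological reading of Theorem \ref{main}. Let $X$ be a free $\Gamma$-CW complex with finitely many orbits of cells, and let $D\subset X$ be a finite subcomplex with $\Gamma D=X$. Dodziuk and Mathai \cite{DM} showed that the normalized Betti numbers of the subcomplexes $FD$ converge to the $\ell^2$-Betti numbers of $X$. The corresponding statement for torsion is as follows. For a vanishing theorem on torsion growth in finite quotients of $X$, see Kar-Kropholler-Nikolov \cite{KKN}.

\begin{cor}
For every $j\geq0$ and every prime $p$,
$$\lim_F\frac{\log|H_j(FD,\Z)_p|}{|F|}=\rho_p(H_j(X,\Z)),$$
and
$$\lim_F\frac{\log|\tors\,H_j(FD,\Z)|}{|F|}=\rho(\tors\,H_j(X,\Z))<\infty.$$
In particular, the torsion of $H_j(FD,\Z)$ grows subexponentially in $|F|$ if $H_j(X,\Z)$ has no $\Z$-torsion.
\end{cor}
\begin{proof}
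Choose representatives in $D$ for the orbits of cells. Then the cellular differential $C_{j+1}(X)\to C_j(X)=:\cP$ is given by a matrix $f$ over $\Z\Gamma$, with cokernel $\cM$. The group $B_j(FD)$ of boundaries is spanned by translates of the rows of $f$, as in Remark \ref{variant}. For any subcomplex $Y\subset X$, the group $H_j(Y,\Z)$ embeds into $\cP/B_j(Y)$. The quotient is $\cP$ modulo the cycles of $Y$, which has no $\Z$-torsion. Hence $\tors\,H_j(Y,\Z)=\tors(\cP/B_j(Y))$. We apply this to $Y=FD$ and $Y=X$, and use Theorem \ref{main}(i).
\end{proof}

\end{document}
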